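# Bi-Lipschitz uniformization under critical curvature bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that scale-invariant integral curvature bounds control a metric up to bi-Lipschitz equivalence. Conformal metrics with bounded $L^{n/2}$ scalar curvature that stay below the sharp bubbling threshold are, after scaling, uniformly bi-Lipschitz to the background metric. Outside conformal classes, noncollapsed manifolds with small $L^{n/2}$ curvature have almost isometric charts of definite size. The same method extends Toro's parametrization theorem to $W^{2,n}$ graphs. It also shows that $e^{nf}$ is comparable to a quasiconformal Jacobian whenever $\nabla f\in L^n(\mathbb R^n)$, and gives the sharp threshold in the $Q$-curvature theorem of Bonk, Heinonen and Saksman.

## 1. Introduction

For $p>n/2$, an $L^p$ curvature bound and noncollapsing control the metric tensor in harmonic coordinates [An, Y]. At the scale-invariant exponent $p=n/2$ this breaks down, because $W^{2,n/2}\not\subset L^\infty$ for $n\ge3$. Conformal factors can then be unbounded [CGW], and the known substitutes are bi-Hölder estimates [ACT, LL]. We show that a suitable diffeomorphism restores two-sided bounds on the metric.

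All manifolds are smooth, connected and without boundary. We write $g_E$ for the Euclidean metric and $B_r$ for the Euclidean ball about $0$. A smooth map $\Phi$ between Riemannian $n$-manifolds has *distortion at most $\delta$* if
$$e^{-\delta}|\xi|\le|d\Phi(\xi)|\le e^{\delta}|\xi|\quad\text{for all tangent vectors }\xi.$$
Such a map, if a diffeomorphism, is $e^\delta$-bi-Lipschitz. A *$\delta$-chart of radius $r$ at $x$* is an embedding $\phi:B_r\to M$ of distortion at most $\delta$ with $\phi(0)=x$.

### 1.1 Scalar curvature in a conformal class

Let $Y_n=n(n-1)|S^n|^{2/n}$.

**Theorem A.** *Let $n\ge3$.*

*(i) Let $(M^n,g_0)$ be closed and let $\Lambda,\kappa,R_0>0$. There is $L=L(g_0,\Lambda,\kappa,R_0)$ with the following property. Suppose that $g=e^{2f}g_0$ has the same volume as $g_0$ and*
$$\|\mathrm{Scal}_g\|_{L^{n/2}(M,g)}\le\Lambda,\qquad \sup_x\|(\mathrm{Scal}_g)_+\|_{L^{n/2}(B_{g_0}(x,R_0),g)}\le Y_n-\kappa .$$
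*Then there is an $L$-bi-Lipschitz diffeomorphism $(M,g)\to(M,g_0)$. Moreover $\|df\|_{L^n}\le L$.*

*(ii) Every metric $g=e^{2f}g_E$ on $\mathbb R^n$ with infinite volume and $\mathrm{Scal}_g\in L^{n/2}(g)$ is bi-Lipschitz diffeomorphic to Euclidean space.*

Under the hypotheses of (i), Aldana, Carron and Tapie [ACT] proved that $e^{nf}$ is an $A_\infty$ weight. They obtained strong $A_\infty$ and bi-Hölder bounds when the local norm of $\mathrm{Scal}_g$ is small, and left open whether the strong $A_\infty$ bound holds up to $Y_n$. In case (ii) they proved the strong $A_\infty$ property. Dong, Li and Xu [DLX] identified the limit distances in the small-norm regime.

By [ACT, §5.3], our bound on $\|df\|_{L^n}$ answers the open question affirmatively. The bi-Lipschitz conclusion is new even for small norm. It shows that every Gromov–Hausdorff limit of these metrics is bi-Lipschitz to $(M,g_0)$.

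### 1.2 Arbitrary metrics

**Theorem B.** *Let $n\ge3$ and $v>0$. There are $\varepsilon_0,c>0$ depending on $n,v$, and $C=C(n)$, such that the following hold for $0<\varepsilon\le\varepsilon_0$.*

*(i) Suppose that $B(o,r)\subset M^n$ has compact closure, that $\operatorname{vol}B(x,s)\ge vs^n$ whenever $d(o,x)+s\le r$, and that $\|\mathrm{Rm}\|_{L^{n/2}(B(o,r))}\le\varepsilon$. Then there is a $C\varepsilon$-chart of radius $cr$ at $o$.*

*(ii) If $M$ is complete, $\operatorname{vol}B(x,s)\ge vs^n$ for all $x,s$, and $\|\mathrm{Rm}\|_{L^{n/2}(M)}\le\varepsilon$, then there is an $e^{C\varepsilon}$-bi-Lipschitz diffeomorphism $\mathbb R^n\to M$.*

*(iii) Fix $D$, and consider the closed manifolds of diameter at most $D$ that satisfy the hypotheses of (i) at every point with $r=1$. Each is $e^{C\varepsilon}$-bi-Lipschitz diffeomorphic to a member of a fixed finite list.*

At this exponent, Ricci flow gives bi-Hölder charts [CHL, LL]. The most general version, due to Lee and Lee [LL], assumes a Sobolev inequality and an upper volume bound, and globally yields a diffeomorphism with $\mathbb R^n$. A Sobolev inequality implies our lower volume bound.

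Martino and Rivière [MR] obtained bi-Lipschitz harmonic coordinates, with continuous metric coefficients, when $\mathrm{Rm}$ is small in the strictly smaller Lorentz space $L^{n/2,1}$. In that space the embedding into $L^\infty$ still holds. Their metrics are assumed in advance to be comparable to $g_E$, with an unspecified constant.

**Corollary C.** *Let $m>n\ge3$ and let $\varepsilon>0$ be small in terms of $n,m$. If $\Sigma^n\to\mathbb R^m$ is a complete immersed submanifold with $\|\mathrm{II}\|_{L^n}\le\varepsilon$, then $\Sigma$ is the image of a $(1+C\varepsilon)$-bi-Lipschitz embedding $\mathbb R^n\to\mathbb R^m$. The graph of every real function in $W^{2,n}_{\rm loc}(\mathbb R^n)$ is locally bi-Lipschitz to $\mathbb R^n$.*

For $n=2$, bi-Lipschitz parametrizations are due to Toro [T] and Müller–Šverák [MŠ]. In even dimensions, [MR] treats the stronger hypothesis that $\mathrm{II}$ is small in $W^{n/2-1,2}$.

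### 1.3 Quasiconformal Jacobians and $Q$-curvature

David and Semmes [DS] introduced strong $A_\infty$ weights in asking which weights are comparable to Jacobians of quasiconformal maps. For a smooth weight $e^{nf}$, this asks when $(\mathbb R^n,e^{2f}g_E)$ is bi-Lipschitz to $\mathbb R^n$.

**Theorem D.** *Let $n\ge2$. In each case below there is a quasiconformal homeomorphism $F$ of $\mathbb R^n$ such that, almost everywhere,*
$$L^{-1}e^{f}|\xi|\le|DF\,\xi|\le Le^{f}|\xi|\quad\text{for all }\xi\in\mathbb R^n .$$

*(i) $f\in W^{1,n}_{\rm loc}$ and $E=\|\nabla f\|_{L^n(\mathbb R^n)}<\infty$. Here $L=\exp(C(n)(E+E^n))$, and $F$ is a smooth diffeomorphism if $f$ is continuous.*

*(ii) $f(x)=\int\log\frac{1+|y|}{|x-y|}\,d\mu(y)$, where $\mu$ is a signed measure with $\mu^+(\mathbb R^n)\le1-\kappa<1$ and $\mu^-(\mathbb R^n)\le\Lambda$. Here $L=L(n,\kappa,\Lambda)$.*

Part (i) was known for $n=2$. For $n\ge3$ it was known that $e^{nf}$ is a strong $A_\infty$ weight [BHS1].

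Part (ii) is due to Bonk and Lang [BL] for $n=2$, and to Bonk, Heinonen and Saksman [BHS2] when $\mu$ has small total variation. For larger mass, Wang obtained quasiconformal maps with constants depending on the individual metric [W1], and uniform strong $A_\infty$ bounds [W2].

To state (ii) geometrically, let $n$ be even and define $Q$ by $(-\Delta)^{n/2}f=Qe^{nf}$. The metric $e^{2f}g_E$ is *normal* if, up to a constant, $f$ is the potential of $d\mu=c_n^{-1}Q\,d\mathrm{vol}$, where $c_n=\frac12(n-1)!\,|S^n|$. Thus normal metrics with $\int Q_+<c_n$ and $\int Q_-<\infty$ are bi-Lipschitz to $\mathbb R^n$, with a constant depending only on $n$ and these two integrals.

### 1.4 Sharpness

* The constant $Y_n$ cannot be increased. On a flat torus take $e^{(n-2)f/2}=1+\chi U_\lambda$, where $U_\lambda$ is a concentrating round bubble and $\chi$ is a cutoff. Then $\|(\mathrm{Scal})_+\|_{n/2}\le Y_n+o(1)$, while a neck pinches between two regions of definite volume.
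* Smallness is needed in Theorem B, as the Eguchi–Hanson metric shows. The exponent $n/2$ cannot be lowered, as connected sums with tiny manifolds show.
* The growth $\exp(CE^n)$ in Theorem D(i) is optimal. For $f=-2\log\min(R,\max(1,|x|))$ we have $E^n=C\log R$. The sphere $|x|=R$ has area comparable to $R^{1-n}$ and encloses definite volume, so the isoperimetric inequality forces $L\ge c\sqrt R$.
* Theorem D(ii) fails for the unit Dirac mass, which gives a cylinder.

### 1.5 Method

We construct a coframe $\omega^1,\dots,\omega^n$, orthonormal for the metric, with each $d\omega^i$ small in a scale-invariant norm. We then find functions $F^i$ with $dF^i-\omega^i$ *uniformly* small. The Hodge projection does not achieve this, but an inequality for closed curves of Bourgain–Brezis–Mironescu type does. The resulting estimate improves a rough bi-Lipschitz chart to an almost isometric one, which allows continuity and blow-up arguments.

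Below, $\langle w\rangle_B$ is the mean of $w$ over $B$, and $a\simeq b$ means $C^{-1}a\le b\le Ca$. Unless stated otherwise, constants depend only on dimensions and exponents.

## 2. Uniform approximation by exact forms

For $1\le p\le n$ define the Morrey norm
$$[G]_p=\sup_{x,r}\;r^{1-n/p}\|G\|_{L^p(B(x,r))},$$
extending $G$ by zero outside its domain. Then $[G]_p\le C\|G\|_{L^n}$, and $[G]_p\le C\|G\|_{L^{n,\infty}}$ if $p<n$.

We will use the following **smoothing remark**. Suppose $u$ is locally Lipschitz and $|du-\omega|\le\beta$ almost everywhere, where the form $\omega$ and the function $\beta>0$ are continuous. Let $\chi_j$ be a locally finite partition of unity with compact supports, and let $u_j$ be sufficiently fine mollifications of $u$. Then $\tilde u=\sum\chi_ju_j$ is smooth and $|d\tilde u-\omega|\le2\beta$.

**Proposition 2.1.** *Let $n\ge 2$ and $n-1<p\le n$. Let $\Omega$ be a ball or $\mathbb R^n$, and let $\omega$ be a smooth $1$-form on $\Omega$ with $[d\omega]_p\le a$, where $a>0$. Then there is $u\in C^\infty(\Omega)$ with $|du-\omega|\le Ca$.*

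For $p=n$ this is a form of the inequalities in [BBM, BB]. We need the Morrey version. Its proof uses the idea of cutting a curve into regular pieces, as in Hernandez–Spector [HS].

*Proof.* Write $G=|d\omega|$, and write $|\gamma|$ for the length of a curve.

*Step 1: regular loops.* Let $\ell\le2\operatorname{diam}\Omega$. Let $\sigma$ be a loop in $\Omega$ with $|\sigma|\le2\ell$ whose arclength measure satisfies $\nu(B(y,r))\le6r$ for all $y,r$. We claim that
$$\Big|\int_\sigma\omega\Big|\le C_1a\ell.\tag{2.1}$$
Fix $x_0\in\sigma$. Apply Stokes' theorem to the cone over $\sigma$ with vertex $z$, and average over $z\in\Omega\cap B(x_0,\ell)$. This set has volume at least $c\ell^n$. Polar coordinates about each $x\in\sigma$ give
$$\Big|\int_\sigma\omega\Big|\le C\int\!\!\int_{B(x,2\ell)}\frac{G(y)}{|x-y|^{n-1}}\,dy\,d\nu(x)\le C\sum_{r}r^{2-n}\int_{N_r}G .$$
Here $r$ runs over $2\ell,\ell,\ell/2,\dots$, and $N_r$ is the $r$-neighbourhood of $\sigma$. We have $N_r\subset B(x_0,3\ell)$ and $|N_r|\le C\ell r^{n-1}$. By Hölder's inequality, the term with index $r$ is at most
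$$Cr^{2-n}\,a\ell^{n/p-1}(\ell r^{n-1})^{1-1/p}=Ca\ell\,(r/\ell)^{1-(n-1)/p}.$$
Since $p>n-1$, summing proves (2.1).

*Step 2: all loops.* Put $K=2C_1$. We claim that $|\int_\gamma\omega|\le Ka|\gamma|$ for every rectifiable loop in $\Omega$. Otherwise there are $\eta>0$, a compact convex set $Z\subset\Omega$, and a loop in $Z$ with
$$\Big|\int_\gamma\omega\Big|\ge Ka|\gamma|+\eta.\tag{2.2}$$
Under uniform convergence with bounded length, the integral is continuous and length is lower semicontinuous. So there is a shortest loop in $Z$ satisfying (2.2). Parametrize it by arclength on $[0,|\gamma|]$.

Call $[s,t]$, with $s<t$, a *detour* if $|\gamma(s)-\gamma(t)|\le(t-s)/2$. The whole interval is a detour. Given a detour, let $\sigma$ be the loop formed by its arc and its chord. Then
$$\Big|\int_\sigma\omega\Big|>C_1a(t-s).\tag{2.3}$$
Indeed, replacing the arc by the chord shortens $\gamma$ by at least $(t-s)/2$, and it would preserve (2.2) if (2.3) failed.

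On the other hand, $|\int_\sigma\omega|\le C(t-s)^2\sup_ZG$. So the lengths of detours are bounded below, and there is a shortest detour, of length $\ell>0$. On it, $|\gamma(s')-\gamma(t')|\ge|s'-t'|/2$ for all $s',t'$. Hence $\ell\le2\operatorname{diam}\Omega$, and a ball of radius $r$ contains length at most $4r$ of the arc and $2r$ of the chord. Now (2.1) contradicts (2.3).

*Step 3: the function.* Fix $x_0\in\Omega$ and set
$$u(x)=\inf\Big\{\int_\gamma\omega+Ka|\gamma|:\ \gamma\text{ a rectifiable path in }\Omega\text{ from }x_0\text{ to }x\Big\}.$$
Closing paths with a segment and using Step 2 shows that $u$ is finite. Appending a segment to a path shows that
$$\Big|u(y)-u(x)-\int_{[x,y]}\omega\Big|\le Ka|x-y|.$$
Thus $u$ is locally Lipschitz and $|du-\omega|\le Ka$ almost everywhere. The smoothing remark finishes the proof. ∎

## 3. Conformal factors on $\mathbb R^n$

We use the following standard facts about $K$-quasiconformal maps of $\mathbb R^n$ into itself [V, G]. They are onto and quasisymmetric. A nonconstant locally uniform limit of such maps is $K$-quasiconformal. Their Jacobians satisfy Gehring's inequality
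$$\langle J^\theta\rangle_B^{1/\theta}\le H\langle J\rangle_B\quad\text{for all balls }B,\tag{3.1}$$
for some $\theta>1$ and $H$. All constants depend only on $n$ and $K$.

**Lemma 3.1.** *Let $1\le p<q<n$ and $\theta=\frac{q(n-p)}{n(q-p)}$. Let $\Phi$ be $K$-quasiconformal, with Jacobian $J$ satisfying (3.1) for this $\theta$. Then*
$$[(GJ^{-1/n})\circ\Phi^{-1}]_p\le C(n,p,q,K,H)\,[G]_q .$$

*Proof.* Given $B'=B(\Phi(x),R)$, let $B=B(x,r)$ be the smallest ball about $x$ containing $\Phi^{-1}(B')$. Quasisymmetry gives $|\Phi(B)|\le CR^n$. After a change of variables, the integral of the $p$-th power over $B'$ is at most
$$\int_B|G|^pJ^{1-p/n}\le|B|\,\langle|G|^q\rangle_B^{p/q}\langle J^\theta\rangle_B^{1-p/q}\le C[G]_q^p\,r^{n-p}\langle J\rangle_B^{1-p/n}\le C[G]_q^pR^{n-p}.\qquad∎$$

**Proposition 3.2.** *Let $n-1<q<n$. There is $\varepsilon_q>0$ such that, if $h\in W^{1,q}_{\rm loc}(\mathbb R^n)$ and $[\nabla h]_q\le\varepsilon\le\varepsilon_q$, then some quasiconformal homeomorphism $F$ of $\mathbb R^n$ satisfies*
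$$|DF-e^hI|\le C\varepsilon e^h\quad\text{a.e.}\tag{3.2}$$
*If $h$ is continuous, $F$ can be taken to be a smooth diffeomorphism.*

Under this hypothesis, Costea [Co] proved that $e^{nh}$ is a strong $A_\infty$ weight.

*Proof.* We may assume $\varepsilon>0$. Let $p=(n-1+q)/2$, and let $\theta$ be as in Lemma 3.1. The Poincaré inequality gives $\|h\|_{BMO}\le C\varepsilon$. By the John–Nirenberg inequality, if $\varepsilon_q$ is small, the weights $e^{nth}$ for $0\le t\le1$ satisfy (3.1) with a fixed $H$.

Assume first that $h$ is smooth and bounded. Call $t\in[0,1]$ *good* if there is a $2$-bi-Lipschitz diffeomorphism $\Phi:(\mathbb R^n,e^{2th}g_E)\to(\mathbb R^n,g_E)$. Clearly $0$ is good.

Let $t$ be good. Then $\Phi$ is $K(n)$-quasiconformal and $J\simeq e^{nth}$. The forms $\omega^i=e^{th}dx^i$ satisfy $|d\omega^i|\le e^{th}|\nabla h|$, so
$$|d(\Phi_*\omega^i)|\le C\,(|\nabla h|J^{-1/n})\circ\Phi^{-1}.$$
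Lemma 3.1 gives $[d(\Phi_*\omega^i)]_p\le C\varepsilon$. Proposition 2.1 provides $u^i$ with $|du^i-\Phi_*\omega^i|\le C\varepsilon$. The map $F_t=(u^1,\dots,u^n)\circ\Phi$ therefore satisfies
$$|DF_t-e^{th}I|\le C\varepsilon e^{th},$$
where $C$ depends neither on $t$ nor on $\sup|h|$.

Choose $\varepsilon_q$ with $C\varepsilon_q\le1/4$. Then $\xi\cdot DF_t\,\xi>0$ for $\xi\ne0$, so $F_t$ is injective. It is quasiconformal, hence onto, and it is $\frac43$-bi-Lipschitz for $e^{2th}g_E$. Consequently every $t'\in[0,1]$ with $|t'-t|\sup|h|\le\log\frac32$ is good. After finitely many steps $1$ is good, and $F_1$ satisfies (3.2).

For general $h$, truncation and mollification give smooth bounded $h_k\to h$ in $L^1_{\rm loc}$ with $[\nabla h_k]_q\le\varepsilon$. By John–Nirenberg, $e^{h_k}\to e^h$ in $L^{2n}_{\rm loc}$. Normalize the corresponding maps by $F_k(0)=0$. A subsequence converges weakly in $W^{1,2n}_{\rm loc}$ and locally uniformly. The convex condition (3.2) passes to the limit, which is therefore nonconstant and quasiconformal.

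If $h$ is continuous, the smoothing remark gives a smooth map satisfying (3.2) with $2C$ in place of $C$. It is a diffeomorphism for the same reason as $F_t$. ∎

The next lemma reduces large $L^n$ norm to small Morrey norm.

**Lemma 3.3.** *Let $\|\nabla f\|_{L^n(\mathbb R^n)}\le E$, $1\le q<n$ and $\varepsilon>0$. Then $f=b+h$, where $b$ is continuous,*
$$\|b\|_\infty\le CE^n\varepsilon^{1-n},\qquad[\nabla h]_q\le C\varepsilon .$$

*Proof.* Let $G=\nabla f$. For $j\in\mathbb Z$ put $A_j=\{2^j\le|G|<2^{j+1}\}$ and $a_j=2^j|A_j|^{1/n}$. Then $\sum a_j^n\le E^n$.

Let $G'$ be the restriction of $G$ to the union of the finitely many $A_j$ with $a_j>\varepsilon$. For every $k$,
$$|\{|G-G'|\ge2^k\}|\le\sum_{j\ge k}\varepsilon^n2^{-jn}.$$
Hence $\|G-G'\|_{L^{n,\infty}}\le C\varepsilon$.

Set $b=\sum_i\partial_i\Gamma*G'_i$, where $\Gamma$ is the fundamental solution of the Laplacian. This function is continuous because $G'\in L^1\cap L^\infty$. Since $\int_A|x-y|^{1-n}dy\le C|A|^{1/n}$ for every measurable $A$,
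$$|b|\le C\sum_{a_j>\varepsilon}a_j\le CE^n\varepsilon^{1-n}.$$
The singular integral $P=\nabla\Delta^{-1}\operatorname{div}$ fixes $G$ and is bounded on $L^{n,\infty}$. So $\nabla(f-b)=P(G-G')$ has $L^{n,\infty}$ norm at most $C\varepsilon$. ∎

**Proof of Theorem D(i).** Take $q=n-\frac12$. If $E$ is small, Proposition 3.2 applies to $f$ and gives $L\le e^{CE}$. Otherwise use Lemma 3.3 with a small dimensional $\varepsilon$, and apply Proposition 3.2 to $h$. This gives $L\le2e^{\|b\|_\infty}\le e^{CE^n}$. If $f$ is continuous, so is $h$. ∎

## 4. Logarithmic potentials

We first treat finitely many atoms. It is essential that the dilatation below does not depend on their number.

**Lemma 4.1.** *Let $p_1,\dots,p_N\in\mathbb R^n$ be distinct. Suppose that every subset of the numbers $\alpha_1,\dots,\alpha_N$ has sum in $[-\Lambda,1-\kappa]$. Then there is a $K(n,\kappa,\Lambda)$-quasiconformal map $\Phi$ of $\mathbb R^n$, locally bi-Lipschitz away from the $p_i$, with*
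$$J_\Phi^{1/n}\simeq\prod_i|x-p_i|^{-\alpha_i}.$$
*The comparison constants depend only on $n,\kappa,\Lambda,N$.*

*Proof.* Put $c=p_1$ and $\alpha=\sum\alpha_i$. For $0\le a<b$ define
$$w(x)=\min\{1,\max(a,|x-c|)/b\}^{-\alpha},\qquad\Theta(x)=c+w(x)(x-c).$$
The map $\Theta$ is the identity outside $B(c,b)$ and a similarity on $B(c,a)$. In between, its singular values are $w$ and $(1-\alpha)w$. It is therefore $K(n,\kappa,\Lambda)$-quasiconformal, with $J_\Theta^{1/n}\simeq w$.

We prove the following by induction on $N$. If all $p_i$ lie in $\bar B(c,b/10)$, there is a $K$-quasiconformal $\Phi$, equal to the identity outside $B(c,b)$, with
$$J_\Phi^{1/n}\simeq\prod_i\min(1,|x-p_i|/b)^{-\alpha_i}.$$
For $N=1$ take $\Theta$ with $a=0$.

For $N>1$ let $d=\operatorname{diam}\{p_i\}$. For some $\rho=100^{-k}d$ with $1\le k\le N^2$, no distance $|p_i-p_j|$ lies in $(\rho/10,10\rho]$. The relation $|p_i-p_j|\le\rho/10$ is then an equivalence relation with at least two classes. Choose a point $c_j$ in each class. The balls $B(c_j,\rho)$ are disjoint and lie in $B(c,2d)$.

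Apply the induction hypothesis in each of these balls, and call the combined map $\Psi$. Put $\Phi=\Theta\circ\Psi$, with $a=2d$. Since $\Theta$ is a similarity on these balls, $\Phi$ is still $K$-quasiconformal. The Jacobian estimate follows from
$$\min\Big(1,\frac{|x-p_i|}{\rho}\Big)\min\Big(1,\frac{\max(2d,|x-c|)}{b}\Big)\simeq\min\Big(1,\frac{|x-p_i|}{b}\Big),$$
which is checked separately for $|x-c|\le2d$ and $|x-c|>2d$. This completes the induction.

To obtain the lemma, use $w=\max(a,|x-c|)^{-\alpha}$ in the outermost step. ∎

**Proof of Theorem D(ii).** Let $K$ be as in Lemma 4.1 and let $p=n-\frac12$. The exponent $\theta$ of Lemma 3.1 tends to $1$ as $q\to n$. So we can fix $q\in(p,n)$, depending only on $n$ and $K$, such that Lemma 3.1 applies to every $K$-quasiconformal map.

Let $\eta>0$. Balls form a Vapnik–Chervonenkis class. Hence every probability measure on $\mathbb R^n$ can be approximated, uniformly on balls, by an atomic probability measure whose number of atoms depends only on $n$ and the accuracy [VC]. Apply this to the normalizations of $\mu^+$ and $\mu^-$. We obtain $\mu_0=\sum_{i=1}^N\alpha_i\delta_{p_i}$ satisfying the hypothesis of Lemma 4.1, with $N\le N(n,\Lambda,\eta)$, such that $\lambda=\mu-\mu_0$ obeys
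$$|\lambda(B)|\le\eta\ \text{ for all open balls }B,\qquad|\lambda|(\mathbb R^n)\le2(1+\Lambda).$$

Let $h=f+\sum\alpha_i\log|x-p_i|$. Then
$$\partial_jh(x)=\int k(y-x)\,d\lambda(y),\qquad k(z)=z_j/|z|^2 .$$
Let $k_T$ be $k$ truncated at heights $\pm T$. For $t>0$ the sets $\{k>t\}$ and $\{k<-t\}$ are open balls. Integrating over $t$ gives $|\int k_T(y-x)\,d\lambda(y)|\le2T\eta$. Also $\|k-k_T\|_{L^q}\le CT^{1-n/q}$. Thus, on every ball of radius $r$,
$$r^{1-n/q}\|\partial_jh\|_{L^q}\le C\eta\,Tr+C(1+\Lambda)(Tr)^{1-n/q}.$$
Taking $Tr=\eta^{-1/2}$ shows that $[\nabla h]_q\to0$ as $\eta\to0$, uniformly in $\mu$.

Let $\Phi$ be given by Lemma 4.1 and put $\tilde h=h\circ\Phi^{-1}$. The chain rule holds outside a finite set, and finite sets are removable for Sobolev functions when $n\ge2$. Lemma 3.1 gives $[\nabla\tilde h]_p\le C(n,K)[\nabla h]_q$, with a constant independent of $N$.

We can therefore fix $\eta=\eta(n,\kappa,\Lambda)$ so small that Proposition 3.2 applies to $\tilde h$, giving a map $\tilde F$. Then $F=\tilde F\circ\Phi$ satisfies
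$$|DF\,\xi|\simeq e^hJ_\Phi^{1/n}|\xi|\simeq e^f|\xi|,$$
with constants depending only on $n,\kappa,\Lambda$. ∎

## 5. Gluing almost isometries

In this section $\delta$ is smaller than a dimensional constant. We use four facts.

**(F1)** If $T$ has distortion at most $\delta$ on a Euclidean ball $B$, with values in $\mathbb R^n$, then $\langle|DT-O|\rangle_B\le C\delta$ for some $O\in O(n)$. This is John's rigidity theorem [J, FJM].

**(F2)** A map $B_r\to\mathbb R^n$ that changes distances by at most $\delta r$ is within $C\delta r$ of an isometry. To see this, normalize $T(0)=0$. Polarization gives $|Tx\cdot Ty-x\cdot y|\le C\delta r^2$, and one tests with $y=re_i/2$.

**(F3)** If $\phi$ is a $\delta$-chart of radius $r$ at $x$, then $\phi(B_s)\supset B(x,e^{-\delta}s)$ for $s\le r$. On $B_{r/2}$, $\phi$ changes distances by a factor at most $e^\delta$. Both statements follow by estimating the length of a path that leaves the chart.

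**(F4)** Suppose $F:U\to\mathbb R^n$ has distortion at most $\delta$, and $B(x,r)$ has compact closure in $U$. Then a branch of $F^{-1}$, translated to the origin, is a $\delta$-chart of radius $e^{-\delta}r$ at $x$. This branch is the exponential map of the flat metric $F^*g_E$.

A map of small distortion can be uniformly close to the identity while its derivative rotates through large angles. A partition of unity alone therefore cannot glue such maps. We first mollify at a variable scale, in the spirit of the Beurling–Ahlfors extension.

**Lemma 5.1.** *Let $U\subset\mathbb R^n$ be open and bounded. Let $T:U\to\mathbb R^n$ have distortion at most $\delta$ and satisfy $|T-\mathrm{id}|\le\delta r$. Then there is $S:\mathbb R^n\to\mathbb R^n$, of distortion at most $C\delta$ and with $|S-\mathrm{id}|\le C\delta r$, such that $S=\mathrm{id}$ outside $U$ and $S=T$ where $\operatorname{dist}(x,U^c)\ge r$.*

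*Proof.* Scale so that $r=1$, and put $d(x)=\operatorname{dist}(x,U^c)$. Choose smooth functions $t:\mathbb R^n\to[0,\frac18]$ and $\chi:\mathbb R^n\to[0,1]$, with gradients bounded by $C$, such that

* $t=\frac18$ on $\{d\le\frac34\}$ and $t=0$ on $\{d\ge1\}$;
* $\chi=0$ on $\{d\le\frac14\}$ and $\chi=1$ on $\{d\ge\frac12\}$.

Let $\zeta$ be a radial mollifier supported in $B_1$. On $\{d>\frac18\}$ put
$$\tilde T(x)=\int T(x+t(x)z)\,\zeta(z)\,dz .$$
Since $\int z\,\zeta=0$, we have $|\tilde T-\mathrm{id}|\le\delta$. For the same reason, for every matrix $O$,
$$D\tilde T(x)-O=\int\big(DT(x+t(x)z)-O\big)\big(I+z\otimes\nabla t(x)\big)\zeta(z)\,dz .$$
By (F1) on $B(x,t(x))$, or directly if $t(x)=0$, the matrix $D\tilde T(x)$ is within $C\delta$ of $O(n)$.

On $\{\frac18<d<\frac34\}$ the scale $t$ is constant, so differentiating the mollifier gives $|D\tilde T-I|\le C\delta$ there. Hence $S=\mathrm{id}+\chi(\tilde T-\mathrm{id})$ has the required properties. ∎

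**Lemma 5.2.** *Let $X,Y$ be Riemannian $n$-manifolds and let $A\subset X$. Let $\psi$ be a map, not necessarily continuous, from the $10$-neighbourhood of $A$ to $Y$. Suppose that for every $a\in A$ there are $\delta$-charts of radius $100$ at $a$ and at $\psi(a)$, and that $\psi$ changes distances in $B(a,10)$ by at most $\delta$.*

*Then there is a map $\Phi$ from a neighbourhood of $A$ to $Y$, of distortion at most $C\delta$, with $d(\Phi,\psi)\le C\delta$.*

*Suppose also that $A=X$, that $X$ and $Y$ are closed, and that $d(\psi x,\psi x')\le1$ implies $d(x,x')<10$. Then $\Phi$ is a diffeomorphism.*

*Proof.* Take a maximal $1$-separated set $\{a_i\}\subset A$. By (F3), we can colour it with $N=N(n)$ colours so that points of the same colour are at distance at least $20$. Let $\phi_i,\phi_i'$ be the charts at $a_i,\psi(a_i)$. By (F2) and (F3), after composing $\phi_i'$ with an orthogonal map,
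$$|\phi_i'^{-1}\psi\phi_i-\mathrm{id}|\le C\delta\quad\text{on }B_8 .$$

Put $r_j=3-j/N$. Let $U_j$ be the union of the balls $B(a_i,r_j)$ of colour at most $j$, and let $U_j'$ be the same union with radius $r_{j+1}$. We construct $\Phi_j:U_j\to Y$ with the two required estimates, starting from $U_0=\emptyset$.

Given $\Phi_j$ and a point $a_i$ of colour $j+1$, apply Lemma 5.1 with $r=1/(2N)$ to
$$T_i=\phi_i'^{-1}\Phi_j\phi_i\quad\text{on }B_8\cap\phi_i^{-1}(U_j).$$
Call the result $S_i$. The map $\phi_i'S_i\phi_i^{-1}$ on $B(a_i,r_{j+1})$ agrees with $\Phi_j$ on the part of that ball lying in $U_j'$. Balls of the same colour are disjoint. So these maps and $\Phi_j|_{U_j'}$ together define $\Phi_{j+1}$. Each step multiplies the errors by a dimensional constant, and we take $\Phi=\Phi_N$.

Under the additional hypotheses, $\Phi$ is a covering map. If $\Phi(x)=\Phi(x')$, then $d(x,x')<10$. A minimizing geodesic from $x$ to $x'$ maps to a loop contained in the chart at $\psi(x)$. This loop is contractible, so $x=x'$. ∎

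## 6. Proof of Theorem B and Corollary C

The use of Coulomb frames to build coordinates goes back to Hélein for surfaces, and to [MR] in higher dimensions. We replace the linear Hodge projection used there by Proposition 2.1.

**Lemma 6.1.** *Let $n\ge3$ and $0<\varepsilon\le\varepsilon(n)$. Suppose there is a $\frac1{10}$-chart of radius $r$ at $x$, on whose image $\|\mathrm{Rm}\|_{L^{n/2}}\le\varepsilon$. Then there is a $C\varepsilon$-chart $\phi$ of radius $r/4$ at $x$. Its image carries an orthonormal frame $(e_i)$ with*
$$\|\nabla e_i\|_{L^n}\le C\varepsilon,\qquad|\partial_i\phi-e_i|\le C\varepsilon .$$

*Proof.* Scale so that $r=1$, and identify the image of the given chart with $B_1$. Norms for $g$ and $g_E$ are comparable. So the Levi-Civita connection, viewed as an $SO(n)$ connection over the Euclidean ball $\bar B_{1/2}$, has curvature at most $C\varepsilon$ in $L^{n/2}$.

Uhlenbeck's theorem [U, Theorems 1.3 and 2.1] gives a $g$-orthonormal frame $(e_i)$ whose connection form $\mathcal A$ satisfies $d^*\mathcal A=0$ and $\|\mathcal A\|_{W^{1,n/2}}\le C\varepsilon$, both with respect to $g_E$. The frame is smooth in the interior by elliptic regularity. By Sobolev embedding, $\|\mathcal A\|_{L^n}\le C\varepsilon$.

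The dual coframe satisfies $d\omega^i=-\sum_j\mathcal A^i_j\wedge\omega^j$, so $\|d\omega^i\|_{L^n}\le C\varepsilon$. Proposition 2.1 gives $F:B_{1/2}\to\mathbb R^n$ with $|dF^i-\omega^i|\le C\varepsilon$. Thus $F$ has distortion at most $C\varepsilon$ with respect to $g$. The $g$-ball $B(x,1/3)$ has compact closure in $B_{1/2}$, so (F4) gives $\phi$. ∎

**Proof of Theorem B(i).** We follow the scheme of Anderson's harmonic radius argument [An]. Scale so that $r=1$, and replace $M$ by $B(o,1)$. Let $\rho(x)$ be the supremum of the radii of $\frac1{10}$-charts at $x$. It is finite because the volume is finite, and it has a positive lower bound on each compact set. By Lemma 6.1, it suffices to bound $\rho(o)$ from below when $\varepsilon$ is small.

Suppose instead that there is a sequence $(M_k,o_k)$ with $\varepsilon_k\to0$ and $\rho(o_k)\to0$. Choose $x_k\in B(o_k,\frac12)$ at which
$$\frac{\rho(x)}{\frac12-d(o_k,x)}$$
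is at most twice its infimum. This infimum is positive and tends to $0$. Rescale so that $\rho(x_k)=1$. Then $\rho\ge\frac14$ on relatively compact balls $B(x_k,R_k)$ with $R_k\to\infty$. By Lemma 6.1, every point of these balls has a $C\varepsilon_k$-chart of radius $\frac1{20}$.

By (F3), each ball of radius $\frac1{50}$ about such a point is covered by $C(n)$ balls of radius $\frac1{100}$. Iterating along geodesics bounds the covering numbers of $B(x_k,R)$ for each fixed $R$. So a subsequence converges in the pointed Gromov–Hausdorff sense to a complete length space $X$. The charts converge to local isometries, so $X$ is a complete flat $n$-manifold.

The charts bound the volumes of balls of radius $\frac1{100}$ from above. The lower volume bound then shows that $B(x_k,R)$ contains at least $c(n)vR^n$ points that are $\frac1{100}$-separated. Hence $X$ has Euclidean volume growth. Every complete flat $n$-manifold other than $\mathbb R^n$ has volume growth $O(R^{n-1})$, so $X=\mathbb R^n$.

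Thus there are maps $\psi_k:B(x_k,20)\to\mathbb R^n$ that change distances by $o(1)$. Apply Lemma 5.2 with all lengths multiplied by $2000$. It gives maps of distortion $o(1)$ from a neighbourhood of $\bar B(x_k,10)$ to $\mathbb R^n$. By (F4), $\rho(x_k)\ge9$ for large $k$, a contradiction. ∎

**Proof of Theorem B(ii).** Fix $o\in M$ and put $R_j=8^j$ for $j\ge0$. By (i), there are $C\varepsilon$-charts $\phi_j$ of radius $100R_j$ at $o$. Every loop lies in one of them, so $M$ is simply connected.

By (F2) and (F3), we can successively compose the charts with orthogonal maps so that $T_j=\phi_{j+1}^{-1}\phi_j$ is within $C\varepsilon R_j$ of the identity on $B_{4R_j}$. Lemma 5.1 gives $S_j$, equal to $T_j$ on $B_{2R_j}$ and to the identity outside $B_{4R_j}$. Define
$$\phi=\phi_0\ \text{ on }B_1,\qquad\phi=\phi_{j+1}\circ S_j\ \text{ on }\{R_j\le|x|\le R_{j+1}\}.$$
Near $|x|=R_j$, both definitions equal $\phi_j$. So $\phi:\mathbb R^n\to M$ is smooth and has distortion at most $C\varepsilon$. Since $\phi^*g$ is complete, $\phi$ is a covering map, and hence a diffeomorphism. ∎

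**Proof of Theorem B(iii).** By (i) and the covering argument above, the class is Gromov–Hausdorff precompact. Multiply all lengths by $100/c$. Then finitely many members suffice so that every member has a map to one of them changing distances by at most $\varepsilon$. Apply Lemma 5.2. ∎

**Proof of Corollary C.** Let $X:\Sigma\to\mathbb R^m$ be the immersion. The Michael–Simon inequality [MS] states that, for compactly supported $u$,
$$\|u\|_{n/(n-1)}\le C(\|\nabla u\|_1+\|Hu\|_1).$$
By Hölder's inequality the last term can be absorbed. The resulting isoperimetric inequality gives $\operatorname{vol}B(x,r)\ge v(n)r^n$ for all intrinsic balls. The Gauss equation gives $\|\mathrm{Rm}\|_{n/2}\le C\varepsilon^2$. By Theorem B(ii), $\Sigma$ is intrinsically $e^{C\varepsilon^2}$-bi-Lipschitz to $\mathbb R^n$.

It remains to compare intrinsic and extrinsic distances. Let $d_\Sigma(x,y)=r$. Theorem B(i) and Lemma 6.1 give a $C\varepsilon^2$-chart $\phi$ of radius $2r$ at $x$, with a frame $(e_i)$. Let $\mathcal E$ be the matrix with columns $dX(e_i)\circ\phi$. These columns are orthonormal, and
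$$\|\nabla\mathcal E\|_{L^n}\le C\varepsilon,\qquad|D(X\circ\phi)-\mathcal E|\le C\varepsilon^2 .$$
By the Sobolev–Poincaré inequality, there is a linear isometric embedding $O$ with
$$\langle|D(X\circ\phi)-O|^{2n}\rangle_{B_{2r}}^{1/2n}\le C\varepsilon.$$
Morrey's inequality gives $|X(\phi(z))-X(x)-Oz|\le C\varepsilon r$ on $B_{2r}$. Taking $z=\phi^{-1}(y)$ yields $|X(y)-X(x)|\ge(1-C\varepsilon)r$. This proves the first assertion.

The graph of a smooth real function $u$ satisfies $\int|\mathrm{II}|^n\,d\mathrm{vol}\le\int|D^2u|^n\,dx$. Suppose now that $u\in W^{2,n}_{\rm loc}$ and $\|D^2u\|_{L^n(\mathbb R^n)}\le\varepsilon$. Apply the first assertion to mollifications $u_k$, normalizing the parametrizations to send $0$ to $(0,u_k(0))$. Since $u_k\to u$ locally uniformly, a subsequence converges to a bi-Lipschitz parametrization of the graph of $u$.

For general $u$ and any $x$, replace $u$ by $\ell+\chi(u-\ell)$. Here $\chi$ is a standard cutoff between $B(x,r)$ and $B(x,2r)$, and $\ell$ is the affine function with the same mean and mean gradient as $u$ on $B(x,2r)$. By the Poincaré inequality, the new Hessian has $L^n$ norm at most $C\|D^2u\|_{L^n(B(x,2r))}$. This is small for small $r$. ∎

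## 7. Proof of Theorem A

We quote two results from [ACT, Theorems 1.2 and 1.6, arXiv numbering]. Under the hypotheses of Theorem A(i), $e^{nf}$ is an $A_\infty$ weight with constants depending only on $g_0,\Lambda,\kappa,R_0$. Under those of A(ii), it is a strong $A_\infty$ weight on $\mathbb R^n$, and hence an $A_\infty$ weight.

An $A_\infty$ weight $w$ is doubling and satisfies $\langle w\rangle_B\le C\exp\langle\log w\rangle_B$. The next lemma turns this into a gradient bound, with no smallness assumption.

**Lemma 7.1.** *Let $n\ge3$, and let $(M,g_0)$ be closed or equal to $(\mathbb R^n,g_E)$. Suppose that $g=e^{2f}g_0$, that $e^{nf}$ is an $A_\infty$ weight, and that $\|\mathrm{Scal}_g\|_{L^{n/2}(g)}\le\Lambda$. Then $\|df\|_{L^n}$ is bounded in terms of $g_0$, $\Lambda$ and the $A_\infty$ constants.*

*Proof.* Balls, integrals and derivatives refer to $g_0$, and constants may depend on the listed data. Let $u=e^{(n-2)f/2}$. Put $W=|\mathrm{Scal}_g|e^{2f}$ in the Euclidean case, and add $1+|\mathrm{Scal}_{g_0}|$ to $W$ in the closed case. Then $\|W\|_{n/2}\le C$, and the Yamabe equation gives $|\Delta u|\le Wu$.

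Let $s=\frac{2n}{n+2}<\frac n2$, so that $s'=\frac{2n}{n-2}$ and $u^{s'}=e^{nf}$. The $A_\infty$ property and Jensen's inequality give
$$\langle u^{s'}\rangle_B^{1/s'}\le C\langle u\rangle_B .\tag{7.1}$$
In particular, $u$ is a doubling weight.

Let $r_0$ be half the injectivity radius and $D$ twice the diameter. Both are infinite on $\mathbb R^n$. Fix $x$, write $d=d(x,\cdot)$, and for $0<r<D$ set
$$m(r)=r^{-n}\int_{B(x,r)}u,\qquad a(r)=r^2\Big(r^{-n}\int_{B(x,r)}W^s\Big)^{1/s}.$$
By Hölder's inequality and (7.1),
$$r^{2-n}\int_{B(x,r)}Wu\le Ca(r)m(r).\tag{7.2}$$

*Slow growth of the means.* For $r<r_0$, Green's identity with $\psi=(r^2-d^2)/2$ gives
$$r^{n+1}m'(r)=\int_{B(x,r)}\big(\psi\,\Delta u-(\Delta\psi+n)u\big).$$
The quantity $\Delta\psi+n$ vanishes on $\mathbb R^n$ and is $O(r^2)$ in the closed case. So (7.2) yields
$$|r(\log m)'(r)|\le Ca(r).\tag{7.3}$$
Hölder's inequality with a weight gives
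$$a(r)^{n/2}\le C\int_{B(x,r)}W^{n/2}\,(d/r)^{1/2}.$$
Here the dual weight $(d/r)^{-2/(n-2)}$ is integrable because $n\ge3$. It follows that $a\le C$ and $\int_0^Da(r)^{n/2}\,dr/r\le C$.

Integrate (7.3) using Hölder's inequality, and use doubling for radii between $r_0$ and $D$. For $r\le R<D$ we get
$$\frac{m(R)}{m(r)}\le C\exp\big(C(\log(R/r))^{1-2/n}\big)\le C\Big(\frac Rr\Big)^{1/2}.\tag{7.4}$$

*A pointwise gradient bound.* Green's representation and (7.2) give
$$|\nabla u(x)|\le C\int d^{1-n}Wu\le C\int_0^Da(r)m(r)\,\frac{dr}{r^2}.\tag{7.5}$$
On $\mathbb R^n$, use the representation with a cutoff on $B(x,R)$. The additional term $Cm(R)/R$ tends to $0$ by (7.4).

If $W\equiv0$, then $u$ is constant. Otherwise we split the integral as in Hedberg's inequality, at
$$\tau=\min\{r_0,\ \mathcal M(W^s)(x)^{-1/(2s)}\},$$
where $\mathcal M$ is the Hardy–Littlewood maximal operator. For $r\le\tau$ we have $a(r)\le C(r/\tau)^2$, so (7.3) gives $m(r)\le Cu(x)$. For $r>\tau$ we use $a\le C$ and (7.4). Then (7.5) becomes
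$$\frac{|\nabla u(x)|}{u(x)}\le C\int_0^\tau\frac{dr}{\tau^2}+C\int_\tau^\infty\Big(\frac r\tau\Big)^{1/2}\frac{dr}{r^2}\le\frac C\tau .$$
Since $W\ge1$ in the closed case, in both cases we obtain
$$|df|^2\le C\,\mathcal M(W^s)^{1/s}.$$
The maximal theorem in $L^{n/(2s)}$ finishes the proof. ∎

Theorem A(ii) now follows from Lemma 7.1 and Theorem D(i). For A(i) we need the following version of D(i).

**Proposition 7.2.** *Let $(M,g_0)$ be closed, and let $f$ be smooth with mean zero and $\|df\|_{L^n}\le E$. Then there is an $L(g_0,E)$-bi-Lipschitz diffeomorphism $(M,e^{2f}g_0)\to(M,g_0)$.*

*Proof.* Fix $\delta=\delta(n)$ small enough for Lemma 5.2, and let $q=n-\frac12$. Rescale $g_0$ so that every exponential map is a $\frac{\delta}{100}$-chart of radius $1000$. Constants may depend on $g_0$. Morrey norms on $M$ are taken over geodesic balls.

*Decomposition.* We claim that for every $\varepsilon>0$ we can write $f=b+h$, with $h$ smooth and
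$$\|b\|_\infty\le C(E,\varepsilon),\qquad\|h\|_{L^n}+[dh]_q\le C\varepsilon .$$
By a partition of unity and the Poincaré inequality, it suffices to treat a function of bounded $W^{1,n}$ norm supported in the ball $B_1$ of a chart. Decompose it by Lemma 3.3. The mean $\langle h\rangle_{B_2}$ is bounded by $C(E,\varepsilon)$, so we can move it into $b$. Then $\|h\|_{L^n(B_2)}\le C\varepsilon$ by John–Nirenberg. Multiply both terms by a cutoff equal to $1$ on $B_1$ and supported in $B_2$. Finally mollify the continuous function $h$, putting the uniformly small error into $b$. This proves the claim.

*Charts for $e^{2h}g_0$.* Fix $a\in M$ and work in exponential coordinates at $a$. Cut off $h$ between $B_{500}$ and $B_{600}$, obtaining $\tilde h$ on $\mathbb R^n$ with $\|\tilde h\|_{L^n}+[\nabla\tilde h]_q\le C\varepsilon$. Let $F$ be the diffeomorphism given by Proposition 3.2, normalized by $F(0)=0$.

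By (3.2) and John–Nirenberg, $\|DF-I\|_{L^{2n}(B_{500})}\le C\varepsilon$. Morrey's inequality gives $|F-\mathrm{id}|\le C\varepsilon$ on $B_{500}$. For small $\varepsilon$, it follows that $F^{-1}(B_{100})\subset B_{101}$. Hence $\exp_a\circ F^{-1}$ is a $(\frac\delta{100}+C\varepsilon)$-chart of radius $100$ at $a$ for $e^{2h}g_0$.

*Gluing.* Apply (F3) to this chart and to $\exp_a$, and use $|F-\mathrm{id}|\le C\varepsilon$. For $\varepsilon=\varepsilon(g_0)$ small, the identity $(M,e^{2h}g_0)\to(M,g_0)$ satisfies all the hypotheses of Lemma 5.2. So these manifolds are $e^{C(n)\delta}$-bi-Lipschitz diffeomorphic. The identity from $e^{2f}g_0$ to $e^{2h}g_0$ is $e^{\|b\|_\infty}$-bi-Lipschitz, which completes the proof. ∎

**Proof of Theorem A(i).** Lemma 7.1 bounds $\|df\|_{L^n}$ in terms of $g_0,\Lambda,\kappa,R_0$. Let $\bar f$ be the mean of $f$. By Proposition 7.2, $e^{-2\bar f}g$ is $L$-bi-Lipschitz diffeomorphic to $g_0$. Since $g$ and $g_0$ have the same volume, $L^{-1}\le e^{\bar f}\le L$. Thus $g$ is $L^2$-bi-Lipschitz diffeomorphic to $g_0$. ∎
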